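\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Bounded cohomology in every degree]{Bounded cohomology in every degree for rank-one isometry groups and free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a closed non-elementary group of isometries of a proper CAT(0)-space which contains a rank-one element. Hamenst\"adt proved that the second bounded cohomology of $G$ with coefficients in $L^p(G)$, $1<p<\infty$, is non-zero. We prove that $H^n_{cb}(G,L^p(G))$ is infinite-dimensional for every $n\ge2$. For acylindrically hyperbolic groups the same construction works with trivial coefficients, and with all superreflexive coefficients subject to one necessary condition. In particular, $H^n_b(F_2,\R)$ is infinite-dimensional for every $n\ge 2$.
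\end{abstract}

\maketitle

\section{Introduction}

Let a topological group $G$ act by linear isometries on a real Banach space $E$. The continuous bounded cohomology $H^n_{cb}(G,E)$ is the cohomology of the complex of continuous bounded equivariant maps $G^{n+1}\to E$, with the homogeneous coboundary $\delta$. We write $H^n_b$ when $G$ is given the discrete topology. The supremum norm induces a seminorm on $H^n_b$, and $\overline H{}^n_b$ is the quotient by the classes of seminorm zero.

Let $X$ be a proper CAT(0)-space. An isometry is \emph{rank-one} if it has an axis that bounds no flat half-plane. A subgroup of $\mathrm{Iso}(X)$ is \emph{non-elementary} if its limit set has at least three points and it fixes no point of $\partial X$.

\subsection*{Previous results}
Let $G<\mathrm{Iso}(X)$ be closed and non-elementary, with a rank-one element. Hamenst\"adt \cite[Theorem 2]{H1} proved that $H^2_b(G,L^p(G))\ne0$ for $1<p<\infty$, and deduced a structure theorem for $G$. She also proved $H^2_{cb}(G,L^p(G))\neq0$, under a transitivity assumption in \cite{H1} and in general in the journal version \cite{H2}. This extended work in negative curvature of Monod--Shalom \cite{MS} and Mineyev--Monod--Shalom \cite{MMS}.

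For discrete groups the natural setting has since become that of acylindrically hyperbolic groups \cite{Os}. The best general results are the following.
\begin{itemize}
\item In degree $2$, after work of Brooks \cite{Br}, Bestvina--Fujiwara \cite{BF} and Hull--Osin \cite{HO}, infinite-dimensionality was proved by Bestvina--Bromberg--Fujiwara \cite{BBF} for all superreflexive modules in which the maximal finite normal subgroup fixes a non-zero vector.
\item In degree $3$, with trivial coefficients, it was proved by Soma \cite{So} for free groups and by Frigerio--Pozzetti--Sisto \cite{FPS} in general.
\item In degrees $n\ge4$, to my knowledge, it was not even known whether $H^n_b(F_2,\R)$ vanishes. Many natural candidate classes, given by cup products, have been shown to be zero \cite{BM2,He,BuF}.
\end{itemize}

\subsection*{New results}
We extend Hamenst\"adt's non-vanishing theorem to all degrees, under the same hypotheses.

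\begin{thm}\label{A}
Let $X$ be a proper CAT(0)-space and let $G<\mathrm{Iso}(X)$ be a closed non-elementary subgroup containing a rank-one element. There is a free subgroup $\Gamma<G$ such that, for every $n\ge2$ and every $1<p<\infty$, the image of the restriction map
\[
H^n_{cb}(G,L^p(G))\longrightarrow H^n_b(\Gamma,L^p(G))
\]
has dimension at least $2^{\aleph_0}$. In particular, $H^n_{cb}(G,L^p(G))$ and $H^n_b(G,L^p(G))$ have dimension at least $2^{\aleph_0}$.
\end{thm}

This applies, for example, to rank-one simple Lie groups and to automorphism groups of regular locally finite trees of valency at least three. One cannot replace $L^p(G)$ by $\R$, since for the latter groups $H^n_{cb}(G,\R)=0$ for all $n>0$ \cite{BM1}. For discrete groups one can.

\begin{thm}\label{B}
Let $G$ be an acylindrically hyperbolic group with maximal finite normal subgroup $K$. Let $G$ act by linear isometries on a superreflexive Banach space $E$ with $E^K\neq0$. Then $\overline H{}^n_b(G,E)$ has dimension at least $2^{\aleph_0}$ for every $n\ge2$. In particular,
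\[
\dim H^n_b(F_2,\R)=2^{\aleph_0}\qquad\text{for every }n\ge2 .
\]
\end{thm}

The condition $E^K\ne0$ is necessary, by averaging over $K$. Theorem \ref{A} is new for $n\ge3$. Theorem \ref{B} is new for $n\ge4$, already for $G=F_2$ and $E=\R$, and for $n=3$ with general coefficients.

\subsection*{Method}
The new ingredient is a finite combinatorial construction, by induction on the degree, of cocycles on families of intervals (Section 2). We place these cocycles on geodesic segments and sum over translates. Summing over translates of a segment is Brooks's idea \cite{Br}, used with coefficients in \cite{BBF}. The reduction to intervals was suggested by the aligned chains of Bucher and Monod \cite{BM1}. In the CAT(0) case we integrate over pairs of points with continuous cut-offs, in the spirit of \cite{H1}. We detect the resulting classes by evaluating them on random paths.

Section 3 proves Theorem \ref{B}; for $F_2$ and $\R$ the proof uses no outside results. Sections 4--6 prove Theorem \ref{A}.

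\section{Interval systems}

A $k$-chain on a set $Y$ is a finitely supported real function on $Y^{k+1}$. We allow $k=-1$, so the boundary $\partial\zeta$ of a $0$-chain is its total mass. We write $[y]$ for the point mass at $y$, and $\|\cdot\|_1$ for the $\ell^1$-norm. Note that $\|\partial\zeta\|_1\le(k+1)\|\zeta\|_1$ for a $k$-chain. In this section $[l,r]$ denotes an interval of integers. For a tuple $\bt$ of integers, $\bt+j$ is obtained by adding $j$ to every entry.

\begin{defn}
Let $k\ge0$ and $\eps>0$. A \emph{$(k,\eps)$-system} consists of an integer $M\geq1$, a finite set $S$, and for each $s\in S$ a non-empty interval $I_s=[l_s,r_s]\subset[1,M]$, an alternating real $k$-cocycle $f_s$ on $I_s$, and a $k$-chain $\zeta_s$ on $I_s$. We extend the function $f_s$ by zero to $\Z^{k+1}$, and require:
\begin{enumerate}
\item[(S1)] $\sum_s|f_s(\bt)|\le(k+1)!$ for every $\bt\in\Z^{k+1}$.
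\item[(S2)] $\sum_s\|\zeta_s\|_1\le1$ and $\sum_s\langle f_s,\zeta_s\rangle=1$.
\item[(S3)] There is $\beta:\Z^k\to[0,\infty)$, with $\beta(\by+1)=\beta(\by)$ for all $\by$, such that $|\partial\zeta_s|\le\beta$ for every $s$ and $\sum_{\by\in[1,2M]^k}\beta(\by)\le\eps$.
\end{enumerate}
\end{defn}

The translation invariance of $\beta$ is needed only for Theorem \ref{A}.

\begin{prop}\label{systems}
A $(k,\eps)$-system exists for every $k\ge0$ and every $\eps>0$.
\end{prop}

\begin{proof}
For $k=0$ take $M\ge1/\eps$, $S=[1,M]$, $I_s=\{s\}$, $f_s(s)=1$, $\zeta_s=[s]/M$ and $\beta=1/M$. It now suffices to construct a $(k+1,\,2\cdot4^k\eps)$-system from a $(k,\eps)$-system.

\emph{Intervals.} Let $A=\{\pm1\}^{S\sqcup\{*\}}$ and $M'=|A|^M$. Order $A$ arbitrarily, and identify the set $A^M$ of words $\omega=\omega_1\cdots\omega_M$ with $[1,M']$ lexicographically. Put
\[
S'=\{(s,v):s\in S,\ v\in A^{l_s-1}\},
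\]
and let $I_{s,v}$ be the interval of words with prefix $v$. For fixed $s$ these intervals partition $A^M$.

Let $\omega\wedge\omega'$ be the first position at which $\omega$ and $\omega'$ differ, or $\infty$ if they are equal. Put
\[
m_s(\omega,\omega')=\min\{\omega\wedge\omega',r_s\},\qquad \sg_s(\omega)=\omega_{r_s}(s)\in\{\pm1\}.
\]
If $\omega,\omega'\in I_{s,v}$, then $m_s(\omega,\omega')\in I_s$.

\emph{Cocycles.} Suppose that for every $y\in Y$ we are given an alternating $k$-cocycle $F_y$ on $Y$. Then
\[
F'(y_0,\dots,y_{k+1})=\sum_i(-1)^iF_{y_i}(y_0,\dots,\widehat{y_i},\dots,y_{k+1})
\]
is alternating. It is a cocycle, because collecting the terms containing $F_{y_i}$ gives
\[
\delta F'(y_0,\dots,y_{k+2})=-\sum_i(-1)^i(\delta F_{y_i})(y_0,\dots,\widehat{y_i},\dots,y_{k+2})=0.
\]
Apply this on $I_{s,v}$, taking for $F_\omega$ the pull-back of $\sg_s(\omega)f_s$ by $m_s(\omega,\cdot)$. We obtain the alternating cocycle
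\begin{equation}\label{newf}
f_{s,v}(\omega^0,\dots,\omega^{k+1})=\sum_i(-1)^i\sg_s(\omega^i)\,f_s\big((m_s(\omega^i,\omega^j))_{j\ne i}\big).
\end{equation}
It depends only on the first $r_s$ letters of its arguments. Being alternating, it therefore vanishes if $\omega^i\wedge\omega^j>r_s$ for some $i\ne j$. Otherwise $m_s$ can be replaced by $\wedge$ in \eqref{newf}. For each $s$, a given tuple lies in at most one $I_{s,v}$. Hence
\[
\sum_{s,v}|f_{s,v}(\omega^0,\dots,\omega^{k+1})|\le\sum_i\sum_s\big|f_s\big((\omega^i\wedge\omega^j)_{j\ne i}\big)\big|\le(k+2)!\,,
\]
which is (S1).

\emph{Chains.} For $t\in[1,M]$ let $\nu_{\omega,t}$ be the uniform probability measure on the words $\omega'$ which agree with $\omega$ in all positions before $t$ and satisfy $\omega'_t(*)=-\omega_t(*)$. These words satisfy $\omega\wedge\omega'=t$. The linear map
\[
\Phi_\omega:\ [t_0]\otimes\dots\otimes[t_j]\longmapsto\nu_{\omega,t_0}\otimes\dots\otimes\nu_{\omega,t_j}
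\]
commutes with $\partial$ and does not increase $\ell^1$-norms. Define
\[
\zeta_{s,v}=\frac1{M'}\sum_{\omega\in I_{s,v}}\sg_s(\omega)\,[\omega]\otimes\Phi_\omega(\zeta_s).
\]
Then $\sum_v\|\zeta_{s,v}\|_1\le\|\zeta_s\|_1$.

Let $\iota_s$ be the involution of $A^M$ which changes the single sign $\omega_{r_s}(s)$. It preserves $I_{s,v}$, reverses $\sg_s$, and does not change $\nu_{\omega,t}$ for $t\le r_s$.

Let $\bt\in I_s^{k+1}$ and pair \eqref{newf} with $[\omega]\otimes\nu_{\omega,t_0}\otimes\dots\otimes\nu_{\omega,t_k}$. The term $i=0$ gives $\sg_s(\omega)f_s(\bt)$. In the other terms the argument $\omega^0=\omega$ enters only through the numbers $m_s(\omega^i,\omega)=t_{i-1}$. Their contribution is therefore the same for $\omega$ and for $\iota_s\omega$, and it cancels when we multiply by $\sg_s(\omega)$ and sum. Thus
\[
\sum_v\langle f_{s,v},\zeta_{s,v}\rangle=\langle f_s,\zeta_s\rangle,
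\]
and (S2) follows.

\emph{Boundaries.} The same involution shows that $\sum_{\omega\in I_{s,v}}\sg_s(\omega)\Phi_\omega(\zeta_s)=0$. Therefore
\[
\partial\zeta_{s,v}=-\frac1{M'}\sum_{\omega\in I_{s,v}}\sg_s(\omega)\,[\omega]\otimes\Phi_\omega(\partial\zeta_s).
\]
The measure $\nu_{\omega,t}$ is uniform on half the points of an interval of $L_t=|A|^{M-t+1}$ integers containing $\omega$. So $\nu_{\omega,t}(\omega')\le\kappa_t(\omega'-\omega)$, where $\kappa_t=\frac2{L_t}1_{(-L_t,L_t)}$ has sum at most $4$. Consequently every $|\partial\zeta_{s,v}|$ is bounded by
\[
\beta'(y_0,\dots,y_k)=\frac1{M'}\sum_{(t_1,\dots,t_k)\in[1,M]^k}\beta(t_1,\dots,t_k)\prod_{i=1}^k\kappa_{t_i}(y_i-y_0).
\]
This function is translation invariant, and its sum over $[1,2M']^{k+1}$ is at most $2\cdot4^k\eps$. This proves (S3).
\end{proof}

From now on $n=k+2$. Given a system, let $\widehat f_s$ be the alternating function of $n+1$ variables in $I_s\sqcup\{-,+\}$ which vanishes unless each of $-$ and $+$ occurs exactly once, and which satisfies
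\[
\widehat f_s(-,+,\bt)=f_s(\bt).
\]
It is a cocycle. Indeed, $\delta\widehat f_s$ is alternating, it vanishes if one of the two signs is absent, and $\delta\widehat f_s(-,+,t_0,\dots,t_{k+1})=\delta f_s(t_0,\dots,t_{k+1})=0$ for $t_i\in I_s$.

We shall also use the identity
\begin{equation}\label{faces}
\partial([x]\otimes[y]\otimes\zeta)=[y]\otimes\zeta-[x]\otimes\zeta+[x]\otimes[y]\otimes\partial\zeta .
\end{equation}

\section{Free groups, and the proof of Theorem \ref{B}}

If $E$ is superreflexive, then so is $E^*$. By Pisier's theorem \cite{Pi} there are $q\in(1,2]$ and $C_E$ such that every finite martingale difference sequence $(d_i)$ in $E^*$ satisfies
\begin{equation}\label{pisier}
\E\Big\|\sum_id_i\Big\|\le C_E\Big(\sum_i\E\|d_i\|^q\Big)^{1/q}.
\end{equation}
For $E=\R$ or a Hilbert space, this follows from orthogonality with $q=2$ and $C_E=1$.

\begin{prop}\label{free}
Let $F=\langle a,b\rangle$ be free, acting by linear isometries on a superreflexive space $E$. Let $e\in E$ be a unit vector and let $n\ge2$. There is a linear map $\alpha\mapsto c_\alpha$ from $\ell^\infty(\mathbb N)$ to the equivariant $n$-cocycles on $F$ with values in the span of $Fe$, such that
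\[
\|c_\alpha\|_\infty\le2^{n-1}(n+1)!\,\|\alpha\|_\infty
\]
and the class of $c_\alpha$ in $H^n_b(F,E)$ has seminorm at least $\limsup_m|\alpha_m|$.
\end{prop}

\begin{proof}
For each $m\ge1$ choose a $(k,1/m)$-system, with data $M_m$, $S_m$, and so on. We take the sets $S_m$ disjoint.

\emph{Blocks.} To the triples $(m,t,\xi)$ with $1\le t\le M_m+1$ and $\xi\in\{\pm1\}^{S_m}$ assign distinct integers $N\ge1$, and put
\[
w(m,t,\xi)=a^{-1}b^{N}ab^{-1}.
\]
All concatenations of these words are reduced. A \emph{block} is an oriented segment of the Cayley tree labelled by some $w(m,t,\xi)$; we call $t$ its \emph{index}.

An edge of an oriented geodesic lies in at most one block of that geodesic. Indeed, the block must begin with the last $a^{-1}$ at or before the edge, and end with the first $b^{-1}$ at or after it.

For $s\in S_m$, an \emph{$s$-segment} is an oriented segment $\sigma$ with a label of the form
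\[
w(m,l_s,\xi_{l_s})\,w(m,l_s+1,\xi_{l_s+1})\cdots w(m,r_s+1,\xi_{r_s+1}).
\]
Put $\theta_{s,\sigma}=\xi_{l_s}(s)\,\xi_{r_s+1}(s)$, and let $g_\sigma\in F$ be the terminal vertex of the first block of $\sigma$.

Define $\tau_{s,\sigma}:F\to I_s\sqcup\{-,+\}$ as follows. Let $x'$ be the vertex of $\sigma$ nearest to $x$. Put $\tau_{s,\sigma}(x)=-$ if $x'$ is the initial vertex, and $\tau_{s,\sigma}(x)=+$ if it is the terminal vertex. Otherwise put $\tau_{s,\sigma}(x)=\min\{t,r_s\}$, where $t$ is the index of the block containing the edge of $\sigma$ that ends at $x'$. Set
\[
c_\alpha(x_0,\dots,x_n)=\sum_m\alpha_m\sum_{s\in S_m}\ \sum_{s\text{-segments }\sigma}\theta_{s,\sigma}\,\widehat f_s(\tau_{s,\sigma}x_0,\dots,\tau_{s,\sigma}x_n)\,g_\sigma e .
\]
In a non-zero term, $\sigma$ is an oriented subsegment of some $[x_i,x_j]$, so the sum is finite. Each term is a cocycle, and the sum is equivariant.

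\emph{Boundedness.} Fix $i\neq j$ and consider the non-zero terms in which $x_i$ is sent to $-$ and $x_j$ to $+$. Let $z_0,\dots,z_k$ be the other arguments, and let $z'_d$ be the projection of $z_d$ to $[x_i,x_j]$. In each such term $z'_d$ is an interior vertex of $\sigma$. The edge of $[x_i,x_j]$ ending at $z_d'$ determines a block, and hence determines $m$ and an index $t_d$, independently of $s$ and $\sigma$.

For each $s\in S_m$ at most one $s$-segment in $[x_i,x_j]$ contains these blocks, and $\tau_{s,\sigma}(z_d)\in\{t_d,t_d-1\}$. By (S1), these terms have total norm at most $2^{k+1}(k+1)!\,\|\alpha\|_\infty$. Summing over the $n(n+1)$ pairs $(i,j)$ gives the stated bound.

\emph{A test functional.} Fix $m$ and write $M=M_m$, $S=S_m$. Choose $\xi_1,\dots,\xi_{M+1}\in\{\pm1\}^S$ independently and uniformly. Put
\[
\gamma_0=1,\qquad\gamma_t=w(m,1,\xi_1)\cdots w(m,t,\xi_t),\qquad\gamma_{\bt}=(\gamma_{t_0},\dots,\gamma_{t_k}).
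\]
Choose $\phi\in E^*$ with $\|\phi\|=\phi(e)=1$, and put
\[
\theta_s=\xi_{l_s}(s)\,\xi_{r_s+1}(s),\qquad e_s=\theta_s\gamma_{l_s}e,\qquad\phi_s=\theta_s\gamma_{l_s}\phi .
\]
Order $S$ so that $r_s$ is non-decreasing. Changing the sign $\xi_{r_s+1}(s)$ negates $e_s$ and $\phi_s$, and leaves $e_{s'}$ and $\phi_{s'}$ unchanged for all $s'$ preceding $s$. Hence $(\phi_s)$ is a martingale difference sequence, and $\E\langle\phi_s,e_{s'}\rangle$ equals $1$ if $s=s'$ and $0$ otherwise.

For a function $c:F^{n+1}\to E$ define
\[
\Psi_m(c)=\sum_{s}\sum_{\bt}\zeta_s(\bt)\,\E\big\langle\phi_s,c(\gamma_0,\gamma_{M+1},\gamma_{\bt})\big\rangle .
\]
By (S2), $|\Psi_m(c)|\le\|c\|_\infty$.

The geodesic $[\gamma_0,\gamma_{M+1}]$ contains only its $M+1$ defining blocks. Its reverse contains none, since there every $a^{-1}$ is followed by $b^{-1}$. Therefore
\[
c_\alpha(\gamma_0,\gamma_{M+1},\gamma_{\bt})=\alpha_m\sum_{s\in S}f_s(\bt)\,e_s ,
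\]
and (S2) gives $\Psi_m(c_\alpha)=\alpha_m$.

\emph{Coboundaries.} Let $h:F^n\to E$ be bounded and equivariant, and let $\bt\in I_s^{k+1}$. The number
\[
\langle\gamma_{l_s}\phi,h(\gamma_{M+1},\gamma_{\bt})\rangle=\langle\phi,h(\gamma_{l_s}^{-1}\gamma_{M+1},\gamma_{l_s}^{-1}\gamma_{\bt})\rangle
\]
does not depend on $\xi_{l_s}$. The number $\langle\gamma_{l_s}\phi,h(\gamma_0,\gamma_{\bt})\rangle$ does not depend on $\xi_{r_s+1}$. So both have mean zero after multiplication by $\theta_s$. By \eqref{faces},
\[
\Psi_m(\delta h)=\sum_{\by\in[1,M]^k}\E\Big\langle\sum_s\partial\zeta_s(\by)\phi_s,\ h(\gamma_0,\gamma_{M+1},\gamma_{\by})\Big\rangle .
\]
Now \eqref{pisier}, (S3), H\"older's inequality and (S2) give
\begin{align*}
|\Psi_m(\delta h)|&\le C_E\|h\|_\infty\sum_{\by}\beta(\by)^{1-1/q}\Big(\sum_s|\partial\zeta_s(\by)|\Big)^{1/q}\\
&\le C_E\|h\|_\infty\,m^{-(1-1/q)}(k+1)^{1/q}.
\end{align*}
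Thus $\|c_\alpha+\delta h\|_\infty\ge|\alpha_m|-o(1)$ as $m\to\infty$, which proves the seminorm bound.
\end{proof}

The kernel of the resulting map $\ell^\infty\to\overline H{}^n_b(F,E)$ consists of null sequences, and $\ell^\infty/c_0$ has dimension $2^{\aleph_0}$. This proves Theorem \ref{B} for $F_2$. (For $E=\R$ the upper bound on the dimension follows by counting cochains.)

\begin{proof}[Proof of Theorem \ref{B}]
We use two published results. First, $G$ contains a hyperbolically embedded subgroup $H=F\times K$ with $F$ free of rank two (\cite[Theorem 6.14]{DGO} and \cite{Os}). Second, if $H$ is hyperbolically embedded in $G$, $E$ is a normed $G$-module and $n\ge2$, then every class in the kernel of $H^n_b(H,E)\to H^n(H,E)$ is the restriction of a class in $H^n_b(G,E)$ \cite[Corollary 2]{FPS}.

Apply Proposition \ref{free} with $e\in E^K$. The cocycles $c_\alpha$ take values in $E^K$, so they pull back to equivariant cocycles on $H$. These are trivial in ordinary cohomology because $H^n(F,E^K)=0$. Hence every $[c_\alpha]$ is the restriction to $F$ of a class in $H^n_b(G,E)$. Restriction does not increase seminorms, so the theorem follows from the case of $F$.
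\end{proof}

\section{Thin pairs}

Let $X$ and $G$ be as in Theorem \ref{A}. Write
\[
(x|y)_u=\tfrac12\big(d(u,x)+d(u,y)-d(x,y)\big).
\]
Call a pair $(u,v)$ \emph{$D$-thin} if
\begin{equation}\label{thin}
(x|v)_u\ge\min\{(x|y)_u,(y|v)_u\}-D\qquad\text{for all }x,y\in X.
\end{equation}
Equivalently, for all $x,y\in X$,
\begin{equation}\label{four}
d(x,v)+d(y,u)\le\max\{d(x,y)+d(u,v),\ d(x,u)+d(y,v)\}+2D.
\end{equation}
This condition is closed, and symmetric in $u$ and $v$. Moving $u$ and $v$ by at most $R$ increases $D$ by at most $2R$.

Here is a criterion for thinness. Let $Y\subset X$, and let $t,h:X\to\R$ be functions with $h|_Y=0$ such that
\begin{equation}\label{crit}
\Big|\,d(x,y)-h(x)-h(y)-|t(x)-t(y)|\,\Big|\le K
\end{equation}
whenever $y\in Y$ or $|t(x)-t(y)|>K$. Then all pairs in $Y$ are $3K$-thin. Indeed, if $|t(x)-t(y)|\le K$, the left side of \eqref{four} is at most $d(x,u)+d(y,v)+6K$. Otherwise \eqref{crit} applies to all six distances, and \eqref{four} follows from the same inequality in $\R$, where it holds with $D=0$.

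We quote two facts.
\begin{itemize}
\item An axis $Y$ which bounds no flat half-plane is \emph{contracting}: there is $B$ such that every ball disjoint from $Y$ has nearest-point projection to $Y$ of diameter at most $B$ \cite[Theorem 5.4]{BF}.
\item The limit set of $G$ is perfect, and the pairs of fixed points of rank-one elements of $G$ are dense among pairs of distinct limit points \cite[Theorem 1.1]{H3}.
\end{itemize}
The next lemma is a form of the standard Schottky construction; compare \cite[Section 5]{BF}.

\begin{lemma}\label{schottky}
After rescaling the metric, there are a free subgroup $\Gamma=\langle a,b\rangle<G$, a point $o\in X$ with $d(o,a^io)=|i|$ for all $i\in\Z$, and $D\ge1$ with the following property. Let $g,g',g''\in\Gamma$, and let $x,u,v$ be within distance $2$ of $go,g'o,g''o$ respectively. Then $(u,v)$ is $D$-thin. If $g'$ lies on the geodesic from $g$ to $g''$ in the Cayley tree, then also $(x|v)_u\le D$.
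\end{lemma}

\begin{proof}
Choose $a_0,b_0\in G$ with contracting axes $Y,Y'$ that have no common endpoint, and choose $o\in Y$.

Let $t(x)$ be the arclength coordinate of the projection of $x$ to $Y$, and let $h(x)=d(x,Y)$. By continuity, the closed ball of radius $h(x)$ about $x$ has projection of diameter at most $B$. If $|t(x)-t(y)|>2B$, these balls about $x$ and $y$ are disjoint. Since the projection is $1$-Lipschitz, the part of $[x,y]$ between them has length at least $|t(x)-t(y)|-2B$. Together with the triangle inequality, this gives \eqref{crit} with $K=2B$. So pairs in $Y$ are uniformly thin, and likewise pairs in $Y'$.

The function $t$ is bounded on $Y'$. Suppose instead that it is unbounded above, say, on a ray in $Y'$ starting at $x$. If $z\in[x,y]$ satisfies $t(x)+K<t(z)<t(y)-K$, then \eqref{crit} gives $2h(z)\le3K$. So the ray contains an unbounded sequence at bounded distance from $Y$, and $Y,Y'$ have a common endpoint. This is a contradiction. By \eqref{crit}, it follows that $(y|y')_o$ is bounded for $y\in Y$, $y'\in Y'$.

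Hence there is $D_0>0$, independent of $N$, such that for distinct $g,g'\in\{a_0^{\pm N},b_0^{\pm N}\}$ the pair $(o,go)$ is $D_0$-thin and $(go|g'o)_o\le D_0$. Put $a=a_0^N$ and $b=b_0^N$, with $N$ so large that both move $o$ by more than $5D_0$.

For a reduced word $g_1\cdots g_m$ in $a^{\pm1},b^{\pm1}$, put
\[
z_i=g_1\cdots g_io,\qquad\ell_i=d(z_{i-1},z_i),\qquad\pi_i(x)=(x|z_i)_{z_{i-1}}.
\]
Thinness of $(z_i,z_{i+1})$ and the bound $(z_{i-1}|z_{i+1})_{z_i}\le D_0$ give
\[
\min\{\ell_i-\pi_i(x),\ \pi_{i+1}(x)\}\le2D_0 .
\]
Let $i(x)$ be the largest $i$ with $\pi_i(x)>2D_0$, or $0$ if there is none. Then $\pi_j(x)\le2D_0$ for $j>i(x)$. By descending induction, $\pi_j(x)\ge\ell_j-2D_0>3D_0$ for $1\le j<i(x)$. Since $\pi_j(z_j)=\ell_j$ and $\pi_{j+1}(z_j)=0$, we have $i(z_j)=j$. In particular $\pi_{j+1}(z_0)\le 2D_0$, so $d(z_0,z_{j+1})\ge d(z_0,z_j)+D_0$. Thus $a$ and $b$ generate a free group.

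Thinness of $(z_j,z_{j+1})$ now gives
\begin{equation}\label{chain}
(x|y)_{z_j}\le3D_0\qquad\text{if }i(x)\le j\le i(y)-2 .
\end{equation}
The $\ell_i$ are bounded. So, with constants independent of the word, $(z_i|z_{i'})_{z_j}=O(1)$ for $i\le j\le i'$.

Put $x'=z_{i(x)}$. If $i(y)\ge i(x)+2$, then \eqref{chain} gives $(x|y)_{x'}=O(1)$ and $(x'|y)_{y'}=O(1)$. Hence
\[
d(x,y)=d(x,x')+d(x',y')+d(y',y)+O(1).
\]
So \eqref{crit} holds with a uniform constant for the set $\{z_0,\dots,z_m\}$ and the functions $t(x)=d(z_0,x')$ and $h(x)=d(x,x')$. Therefore all pairs in $\Gamma o$ are uniformly thin. Rescale so that $d(o,ao)=1$, and take $D$ large.
\end{proof}

Fix $\Gamma,o,D$, and put $\rho=2D+1$. In the rest of this section, implicit constants depend only on $D$. A \emph{long pair} is a $D$-thin pair $(u,v)$ with $d(u,v)\ge\ell_0$, where $\ell_0$ is sufficiently large in terms of $D$. For a long pair write
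\[
\ell=d(u,v),\qquad\pi(x)=(x|v)_u\in[0,\ell].
\]
We say that $(u,v)$ \emph{separates} $(x,y)$ if $\pi(x)\le\rho$ and $\pi(y)\ge\ell-\rho$.

When $x,y$ are fixed we write $\bar z=(z|y)_x$. This function is $1$-Lipschitz, and on $[x,y]$ it is the distance from $x$.

\begin{lemma}\label{sep}
Let $(u,v)$ be a long pair.
\begin{enumerate}
\item If $\pi(x)\le K$ and $\pi(y)>K+2D+1$, then $d(u,[x,y])\le2K+3D+1$.
\item If $(u,v)$ separates $(x,y)$, then $u$ and $v$ lie within $O(1)$ of $[x,y]$, we have $\bar v=\bar u+\ell+O(1)$, and for all $z\in X$
\[
\pi(z)=\min\{\ell,\max\{0,\bar z-\bar u\}\}+O(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $z\in[x,y]$ with $\pi(z)=K+D+1$. By \eqref{thin}, $(x|z)_u\le K+D$ and $(z|y)_u\le K+2D+1$. The sum of these two products is $d(u,z)+(x|y)_u\geq d(u,z)$.

(2) The first assertion follows from (1) and symmetry. We have $(x|y)_u\le\rho+D$ by \eqref{thin}, and $(u|y)_v\le\rho$. Hence $d(x,y)=d(x,u)+\ell+d(v,y)+O(1)$ and $\bar u=d(x,u)+O(1)$. Expanding the Gromov products gives
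\[
\bar z-\bar u=\pi(z)-(x|z)_u+(y|z)_v+O(1).
\]
Taking $z=v$ gives the formula for $\bar v$. By \eqref{thin}, $(x|z)_u\le\rho+D$ unless $\pi(z)\le\rho+D$. Likewise $(y|z)_v\le\rho+D$ unless $\pi(z)\ge\ell-\rho-D$. Both products are non-negative, so the formula for $\pi(z)$ follows.
\end{proof}

For a long pair $(u,v)$, let $x_u$ be the point of $[u,x]$ at distance $\min\{\rho,d(u,x)\}$ from $u$. Define the continuous cut-off
\[
\chi_-(x)=\min\{1,\max\{0,\ d(x_u,v)-\ell\}\}.
\]
Define $\chi_+$ in the same way with $u$ and $v$ exchanged.

\begin{lemma}\label{cut}
The following statements and their symmetric versions for $\chi_+$ hold.
\begin{enumerate}
\item If $\chi_-(x)>0$, then $\pi(x)\le\rho$. If $\pi(x)\le D$ and $d(u,x)\ge\rho$, then $\chi_-(x)=1$.
\item For all $x,y,z\in X$ there is a point $w$ within $O(1)$ of $[x,y]$ such that every long pair $(u,v)$ which separates $(x,y)$ and has $\bar z\le\bar u$ satisfies
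\[
|\chi_-(x)-\chi_-(z)|=O\big(1/(1+d(u,w))\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $d(x_u,v)-\ell=d(u,x_u)-2\pi(x_u)$ and $\pi(x_u)\le\pi(x)$. This gives the second assertion. If $\pi(x)>\rho$, then $d(u,x_u)=\rho$, and \eqref{thin} gives $\pi(x_u)\ge\rho-D>\rho/2$. So $\chi_-(x)=0$.

(2) If there is no such pair, take $w=x$. Otherwise choose one, $(w,w')$, with $\bar w$ within $1$ of the infimum over all such pairs. For any other such pair $(u,v)$ we have $d(u,w)=\bar u-\bar w+O(1)$. We may assume that this number is large.

Apply Lemma \ref{sep}(2) to $(w,w')$. It shows that $(x|w')_w$ and $(z|w')_w$ are $O(1)$, whereas
\[
(u|w')_w\geq\min\{\ell_0,d(u,w)\}-O(1).
\]
By Lemma \ref{sep}(1), both $[u,x]$ and $[u,z]$ pass within $O(1)$ of $w$. So for some $r=d(u,w)-O(1)$, the points at distance $r$ from $u$ on these two geodesics are $O(1)$ apart. Convexity of the metric gives $d(x_u,z_u)=O(\rho/r)$.
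\end{proof}

\section{Cocycles with values in finitely many copies of $L^p(G)$}

Fix $n=k+2\geq2$, $1<p<\infty$, and a left Haar measure $\mu$ on $G$. From now on constants may depend on $X,G,\mu,\Gamma,o,D,n,p$, but on nothing else.

For a finite set $\mathcal A$ and a Borel set $Z\subset X$, let $1_Z$ be the operator on $L^p(G\times\mathcal A)$ of multiplication by the indicator of $\{(g,\alpha):go\in Z\}$. We say that $\phi$ is \emph{supported over $Z$} if $1_Z\phi=\phi$. We regard functions on $X^{n+1}$ as functions on $G^{n+1}$ and on $\Gamma^{n+1}$ through the orbit of $o$.

\begin{prop}\label{finite}
There is $C$ such that for every $\eps>0$ there are a finite set $\mathcal A$, a continuous $G$-equivariant cocycle $c:X^{n+1}\to E=L^p(G\times\mathcal A)$, a ball $Z\subset X$, and a linear functional $\Psi$ on the functions $\Gamma^{n+1}\to E$, with the following properties.
\begin{enumerate}
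\item[(a)] For every $\bx=(x_0,\dots,x_n)$ we have $\|c(\bx)\|\le C$, and $c(\bx)$ is supported over the $C$-neighbourhood of $\bigcup_{i,j}[x_i,x_j]$.
\item[(b)] For every $\eta>0$ there is $R$ such that for every $\bx$ there is a union $W$ of at most $C$ balls of radius $R$ with $\|c(\bx)-1_Wc(\bx)\|\le\eta$.
\item[(c)] $\Psi(F)$ depends only on the vectors $1_ZF(\boldsymbol\gamma)$, for $\boldsymbol\gamma$ in a fixed finite subset of $\Gamma^{n+1}$. Moreover $\Psi(c)=1$.
\item[(d)] Every bounded $\Gamma$-equivariant $h:\Gamma^n\to E$ satisfies
\[
|\Psi(\delta h)|\le C\eps^{1/p}\sup_{\boldsymbol\gamma}\|1_Zh(\boldsymbol\gamma)\|.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Take a $(k,\eps)$-system. Choose an integer $L\ge|S|$ such that $L/M$ exceeds a sufficiently large constant.

\smallskip
\emph{Step 1: a measure on pairs of points.}
Put $\vol(Z)=\mu\{g:go\in Z\}$. This is a $G$-invariant measure on $X$. Balls centred on $Go$ have positive volume. Every ball of radius $R$ has volume at most $\vol B(o,2R)$, which is finite because $G$ acts properly.

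Let $N\subset X$ be a maximal $1$-separated set. Let $\nu$ be the image of $\vol$ under a Borel map $X\to N$ that moves points by at most $1$. Write $Z^{+r}$ for the closed $r$-neighbourhood of $Z$. For all $g\in G$ we have $\nu(g^{-1}Z)\le\vol(Z^{+1})$ and $\vol(Z)\le\nu(g^{-1}Z^{+1})$.

To $(g,z)\in G\times N$ associate the pair $(u,v)=(go,gz)$. By Fubini's theorem,
\begin{align}
(\mu\otimes\nu)\{u\in Z_1,\ v\in Z_2\}&\le\vol(Z_1)\vol(Z_2^{+1}),\label{upper}\\
(\mu\otimes\nu)\{u\in Z_1,\ v\in Z_2^{+1}\}&\ge\vol(Z_1)\vol(Z_2).\label{lower}
\end{align}
We shall only use pairs with $d(u,v)\le10L(M+1)$. So let $N_0$ be the finite set of $z\in N$ with $\nu\{z\}>0$ and $d(o,z)\le10L(M+1)$. Put $\mathcal A=N_0\times S$ and $\Omega=G\times\mathcal A$, with the product of $\mu$, $\nu$ and counting measure. Rescaling each copy of $L^p(G)$ identifies $L^p(\Omega)$ isometrically with $E$. We work in $L^p(\Omega)$.

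\smallskip
\emph{Step 2: the cocycle.}
Call $\omega=(g,z,s)\in\Omega$ \emph{admissible} if its pair $(u,v)$ is $D$-thin and
\[
10L|I_s|\le d(u,v)\le10L(|I_s|+1),
\]
where $|I_s|=r_s-l_s+1$. Such a pair is long. For admissible $\omega$ and $x\in X$ define a measure on $I_s\sqcup\{-,+\}$ by
\begin{multline*}
P_\omega(x)=\chi_-(x)[-]+\chi_+(x)[+]\\
+\big(1-\chi_-(x)-\chi_+(x)\big)\int_0^1\Big[\min\Big\{r_s,\ l_s+\Big\lfloor\frac{\pi(x)+\vartheta}{10L}\Big\rfloor\Big\}\Big]\,d\vartheta .
\end{multline*}
By Lemma \ref{cut}(1) we have $\chi_-\chi_+=0$, so this is a probability measure. It depends continuously on $(u,v,x)$. Put
\[
c_0(\bx)(\omega)=\big\langle\widehat f_s,\ P_\omega(x_0)\otimes\dots\otimes P_\omega(x_n)\big\rangle
\]
for admissible $\omega$, and $c_0(\bx)(\omega)=0$ otherwise.

For each $\omega$ this is a continuous alternating cocycle in $\bx$, bounded by $(k+1)!$. It vanishes unless $(u,v)$ separates some $(x_i,x_j)$. Lemma \ref{sep}(2) thus gives the support statement in (a). As $\bx$ ranges over a bounded set, the supports lie in a fixed set of finite measure. By dominated convergence, $c_0:X^{n+1}\to L^p(\Omega)$ is continuous. It is equivariant by construction.

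\smallskip
\emph{Step 3: the norm of the cocycle.}
Fix $\bx$. For each ordered pair $i\neq j$ we define two functions on $\Omega$. Write $(x,y)=(x_i,x_j)$, and let $z_0,\dots,z_k$ be the remaining entries. Using the coordinate $\bar z=(z|y)_x$, put
\[
t_d=\lfloor\bar z_d/10L\rfloor,\qquad\bt=(t_0,\dots,t_k),\qquad q(\omega)=\lfloor\bar u/10L\rfloor .
\]
Let $w_d$ and $w'_d$ be the points given for $(x,y,z_d)$ by Lemma \ref{cut}(2) and by its symmetric version. For admissible $\omega$ whose pair separates $(x,y)$, set
\begin{align*}
A_{ij}(\omega)&=\sum_{\mathbf e\in\{-4,\dots,1\}^{k+1}}\big|f_s(\bt+\mathbf e-q(\omega)+l_s)\big|,\\
B_{ij}(\omega)&=\sum_{d=0}^k\Big(\frac1{1+d(u,w_d)}+\frac1{1+d(v,w'_d)}\Big).
\end{align*}
For all other $\omega$, set both functions equal to zero. We claim that
\begin{equation}\label{major}
|c_0(\bx)|\le C\sum_{i\ne j}(A_{ij}+B_{ij}).
\end{equation}

Fix an admissible $\omega$. Suppose first that it separates some $(x,y)=(x_i,x_j)$, and that $\bar z_d\le\bar u$ for some $d$. Then $\pi(x)$ and $\pi(z_d)$ are $O(1)$, so $P_\omega(x)$ and $P_\omega(z_d)$ are supported on $\{-,l_s\}$. Since $\widehat f_s$ is alternating and bounded,
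\[
|c_0(\bx)(\omega)|\le C\|P_\omega(x)-P_\omega(z_d)\|_1=2C|\chi_-(x)-\chi_-(z_d)|.
\]
This is $O(B_{ij}(\omega))$ by Lemma \ref{cut}(2). The case $\bar z_d\ge\bar v$ is the same, using $y$ and the set $\{r_s,+\}$.

In the remaining case, every separated pair $(x_i,x_j)$ has $\bar u<\bar z_d<\bar v$ for all $d$. Then $\pi(z_d)=\bar z_d-\bar u+O(1)$. So the integer part in the definition of $P_\omega(z_d)$ lies between $t_d-q-2$ and $t_d-q+1$, where $q=q(\omega)$. Taking the minimum with $r_s$ lowers the result by at most $2$. Hence, in the expansion of $c_0(\bx)(\omega)$, the terms with $-$ in place $i$ and $+$ in place $j$ contribute at most $A_{ij}(\omega)$. This proves \eqref{major}.

We now estimate $A_{ij}$. For fixed $s$ and $q$, Lemma \ref{sep}(2) confines each of $u$ and $v$ to a union of $O(L)$ balls of radius $O(1)$. By \eqref{upper}, the corresponding set of $\omega$ has measure $O(L^2)$. Substituting $m=q-l_s$ gives
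\[
\|A_{ij}\|_p^p\le CL^2\sum_{\mathbf e}\sum_{m\in\Z}\sum_s|f_s(\bt+\mathbf e-m)|^p=O(ML^2).
\]
Here we used (S1), and the fact that at most $M$ values of $m$ contribute for each $\mathbf e$. Also, $A_{ij}$ vanishes unless $|q-t_0|\le M+4$, so it is supported over a ball of radius $O(ML)$.

Next consider $B_{ij}$. For fixed $s$ and an integer $m\ge0$, the condition $m\le d(u,w_d)<m+1$ confines $u$ to two balls of radius $O(1)$, and $v$ to $O(L)$ such balls. It therefore defines a set of measure $O(L)$. The same holds for $v$ and $w'_d$. Since $p>1$ and $|S|\le L$,
\[
\|B_{ij}\|_p^p\le C|S|L\sum_{m\ge0}(1+m)^{-p}=O(L^2).
\]
Moreover, outside the balls of radius $R'+10L(M+1)$ about the points $w_d,w'_d$, the same estimate holds with the sum restricted to $m\ge R'-1$. This bound tends to $0$ as $R'\to\infty$, uniformly in $\bx$.

It follows that
\[
c=(ML^2)^{-1/p}c_0
\]
satisfies (a) and (b).

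\smallskip
\emph{Step 4: a random path.}
Let $\xi_1,\dots,\xi_{2M}$ be independent uniform signs. Put $\gamma_0=1$ and
\[
\gamma_t=\gamma_{t-1}\,a^{5L}b^{\xi_t}a^{5L}.
\]
For $s\in S$ and $0\le j<M$, write $l=l_s+j$ and $r=r_s+j$. Then $1\le l\le r<2M$. Put
\begin{align*}
U&=\{\gamma_l\,a^{-5L}b^{-1}a^{-i}:2L\le i\le3L\},\\
V&=\{\gamma_r\,a^{5L}b\,a^{i}:2L\le i\le3L\},\\
Q_{s,j}&=\{(g,z,s)\in\Omega:\ u\in(Uo)^{+1},\ v\in(Vo)^{+2}\}.
\end{align*}
Any two of the group elements just listed differ by a reduced word with $O(M)$ letters $b^{\pm1}$. By Lemma \ref{schottky}, the distance between their orbit points equals their word distance up to $O(M)$. This error is small compared with $L$.

In particular, if $u\in(Uo)^{+1}$ and $v\in(Vo)^{+2}$, then
\[
d(u,v)\in10L|I_s|+[4L,6L]+O(M),
\]
and $(u,v)$ is $D$-thin. So $Q_{s,j}$ consists of admissible points, and the restriction to $N_0$ loses no measure. Each of $Uo$ and $Vo$ consists of $L+1$ orbit points at mutual distance at least $1$. Hence \eqref{lower} shows that
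\begin{equation}\label{mass}
Q_{s,j}\text{ has measure at least }L^2/C .
\end{equation}

On $Q_{s,j}$ we have $d(o,u)\in10Ll-[2L,8L]+O(M)$, for either value of $\xi_l$. So for each outcome $\xi$ the sets $Q_{s,j}$ are pairwise disjoint. Let $Z$ be a ball over which all of them lie, for all outcomes.

Let $\omega\in Q_{s,j}$. For $l\le t\le r$ we have
\[
\pi(\gamma_to)\in10L(t-l)+[7L,8L]+O(M),
\]
so $P_\omega(\gamma_to)=[t-j]$.

If $\xi_l=1$, then $U$ lies on the tree geodesic from $\gamma_0$ to any element of $V$. Lemmas \ref{schottky} and \ref{cut}(1) then give $P_\omega(o)=[-]$. If $\xi_l=-1$, the path from $\gamma_0$ joins the path from $U$ to $V$ at $\gamma_la^{-5L}$. Then $\pi(o)\in[2L,3L]+O(M)$, so $P_\omega(o)$ is supported in $I_s$. Symmetrically, $P_\omega(\gamma_{2M}o)$ equals $[+]$ if $\xi_{r+1}=1$, and is supported in $I_s$ otherwise.

Thus, for $\bt\in I_s^{k+1}$ and $\omega\in Q_{s,j}$,
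\begin{equation}\label{value}
c_0(\gamma_0,\gamma_{2M},\gamma_{\bt+j})(\omega)=
\begin{cases}f_s(\bt)&\text{if }\xi_l=\xi_{r+1}=1,\\0&\text{otherwise.}\end{cases}
\end{equation}

\smallskip
\emph{Step 5: the functional.}
Let $\av_{s,j}$ denote the mean value over $Q_{s,j}$. Define
\[
\Psi_0(F)=\frac4M\sum_{s,j}\sum_{\bt}\zeta_s(\bt)\,\E\Big[\xi_{l_s+j}\,\xi_{r_s+j+1}\,\av_{s,j}F(\gamma_0,\gamma_{2M},\gamma_{\bt+j})\Big].
\]
By \eqref{value} and (S2), $\Psi_0(c_0)=1$.

Let $h$ be as in (d), and put $H=\sup\|1_Zh(\boldsymbol\gamma)\|$. Let $\bt\in I_s^{k+1}$. Translating by $\gamma_l^{-1}$ shows that $\av_{s,j}h(\gamma_{2M},\gamma_{\bt+j})$ does not depend on $\xi_l$. Also, $\av_{s,j}h(\gamma_0,\gamma_{\bt+j})$ does not depend on $\xi_{r+1}$. So the first two faces in \eqref{faces} contribute zero, and
\[
|\Psi_0(\delta h)|\le\frac4M\,\E\sum_{\by\in[1,2M]^k}\sum_{s,j}|\partial\zeta_s(\by-j)|\,\big|\av_{s,j}h(\gamma_0,\gamma_{2M},\gamma_{\by})\big| .
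\]
The weights $|\partial\zeta_s(\by-j)|$ have total sum at most $(k+1)M$. By (S3), each is at most $\beta(\by)$. For each $\by$ and each outcome, disjointness, Jensen's inequality and \eqref{mass} give
\[
\sum_{s,j}\big|\av_{s,j}h(\gamma_0,\gamma_{2M},\gamma_{\by})\big|^p\le CL^{-2}H^p .
\]
H\"older's inequality with respect to the weights now yields
\[
|\Psi_0(\delta h)|\le\frac4M\big((k+1)M\big)^{1-1/p}\big(C\eps L^{-2}H^p\big)^{1/p}=O\big(\eps^{1/p}(ML^2)^{-1/p}H\big).
\]
So $\Psi=(ML^2)^{1/p}\Psi_0$ satisfies (c) and (d).
\end{proof}

\section{Proof of Theorem \ref{A}}

It remains to place all these cocycles in a single copy of $L^p(G)$. We do this with right translations.

Apply Proposition \ref{finite} with $\eps=1/m!$ for $m\ge1$, obtaining $\mathcal A_m,c_m,Z_m,\Psi_m$. Enlarge the ball $Z_m$ so that it contains the $C$-neighbourhoods of all geodesics between the finitely many orbit points used by $\Psi_m$. By (a), for every tuple $\boldsymbol\gamma$ used by $\Psi_m$ and for \emph{every} $m'$, the vector $c_{m'}(\boldsymbol\gamma)$ is supported over $Z_m$.

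Choose $R_m\ge\operatorname{diam}Z_m$ at least twice the radius given by (b) for $c_m$ and $\eta=1/|\mathcal A_m|$. Since $Go$ is unbounded, we can inductively choose $g_\alpha\in G$ for $\alpha\in\bigsqcup_m\mathcal A_m$ such that
\[
d(g_\alpha o,g_{\alpha'}o)>\max\{R_m,R_{m'}\}\qquad\text{for distinct }\alpha\in\mathcal A_m,\ \alpha'\in\mathcal A_{m'} .
\]
If $\operatorname{diam}Z\le R_m$, $\alpha\in\mathcal A_m$ and $\alpha'\ne\alpha$, it follows that
\begin{equation}\label{disjoint}
\{g:gg_\alpha o\in Z\}\cap\{g:gg_{\alpha'}o\in Z\}=\emptyset .
\end{equation}

Let $T_\alpha$ be the right translation $\psi\mapsto\psi(\,\cdot\,g_\alpha)$, multiplied by the positive constant that makes it an isometry of $L^p(G)$. It commutes with left translations. Define bounded equivariant operators
\begin{align*}
J_m&:L^p(G\times\mathcal A_m)\to L^p(G),& J_m\phi&=\sum_{\alpha\in\mathcal A_m}T_\alpha\phi(\cdot,\alpha),\\
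K_m&:L^p(G)\to L^p(G\times\mathcal A_m),& K_m\psi&=(T_\alpha^{-1}\psi)_{\alpha\in\mathcal A_m}.
\end{align*}
We have $\|J_m\|\le|\mathcal A_m|$. By \eqref{disjoint}:
\begin{enumerate}
\item[(i)] $J_m$ is isometric on functions supported over a set of diameter at most $R_m$.
\item[(ii)] $\|1_{Z_m}K_m\psi\|\le\|\psi\|$ for all $\psi$.
\item[(iii)] $1_{Z_m}K_mJ_{m'}1_{Z_m}$ equals $1_{Z_m}$ if $m'=m$, and is zero otherwise.
\end{enumerate}

Split the set $W$ of (b) into at most $C$ disjoint Borel pieces of diameter at most $R_m$. Then (a), (b) and (i) give $\|J_mc_m\|_\infty\le C^2+1$. So for every $\lambda\in(0,1)$ the series
\[
c^\lambda=\sum_{m\ge1}\lambda^mJ_mc_m
\]
converges uniformly. It defines a continuous bounded equivariant cocycle $G^{n+1}\to L^p(G)$. By (iii) and (c),
\[
\Psi_m(K_mc^\lambda)=\lambda^m .
\]

Let $\lambda_1,\dots,\lambda_r\in(0,1)$ be distinct. Suppose that $\sum_ia_ic^{\lambda_i}$, with $a_i\in\R$, restricts on $\Gamma$ to $\delta h$ for a bounded $\Gamma$-equivariant $h$. Apply (d) to $K_mh$ and use (ii). This gives
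\[
\Big|\sum_ia_i\lambda_i^m\Big|\le C\,(m!)^{-1/p}\,\|h\|_\infty\qquad\text{for all }m .
\]
The right side decays faster than any exponential. Considering the largest $\lambda_i$ with $a_i\neq0$, we conclude that all the $a_i$ vanish.

Hence the classes of the cocycles $c^\lambda$, $0<\lambda<1$, are linearly independent in $H^n_b(\Gamma,L^p(G))$. The restriction map factors through $H^n_b(G,L^p(G))$, so all assertions of Theorem \ref{A} follow. \qed

\begin{thebibliography}{MMS}

\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg, K. Fujiwara, \emph{Bounded cohomology with coefficients in uniformly convex Banach spaces}, Comment. Math. Helv. 91 (2016); arXiv:1306.1542.

\bibitem[BF]{BF} M. Bestvina, K. Fujiwara, \emph{A characterization of higher rank symmetric spaces via bounded cohomology}, Geom. Funct. Anal. 19 (2009); arXiv:math/0702274.

\bibitem[Br]{Br} R. Brooks, \emph{Some remarks on bounded cohomology}, in: Riemann surfaces and related topics, Ann. of Math. Stud. 97, Princeton, 1981.

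\bibitem[BuF]{BuF} M. Bucher, R. Frigerio, \emph{Cup products with volume classes in bounded cohomology}, arXiv:2611.32555.

\bibitem[BM1]{BM1} M. Bucher, N. Monod, \emph{The bounded cohomology of $\mathrm{SL}_2$ over local fields and $S$-integers}, arXiv:1609.05013.

\bibitem[BM2]{BM2} M. Bucher, N. Monod, \emph{The cup product of Brooks quasimorphisms}, Forum Math. 30 (2018).

\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel, D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

\bibitem[FPS]{FPS} R. Frigerio, M. B. Pozzetti, A. Sisto, \emph{Extending higher-dimensional quasi-cocycles}, J. Topol. 8 (2015); arXiv:1311.7633.

\bibitem[H1]{H1} U. Hamenst\"adt, \emph{Isometry groups of proper CAT(0)-spaces}, arXiv:0810.3755.

\bibitem[H2]{H2} U. Hamenst\"adt, \emph{Isometry groups of proper CAT(0)-spaces of rank one}, Groups Geom. Dyn. 6 (2012).

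\bibitem[H3]{H3} U. Hamenst\"adt, \emph{Rank-one isometries of proper CAT(0)-spaces}, Contemp. Math. 501 (2009); arXiv:0810.3794.

\bibitem[He]{He} N. Heuer, \emph{Cup product in bounded cohomology of the free group}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 21 (2020).

\bibitem[HO]{HO} M. Hull, D. Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. 13 (2013).

\bibitem[MMS]{MMS} I. Mineyev, N. Monod, Y. Shalom, \emph{Ideal bicombings for hyperbolic groups and applications}, Topology 43 (2004).

\bibitem[MS]{MS} N. Monod, Y. Shalom, \emph{Cocycle superrigidity and bounded cohomology for negatively curved spaces}, J. Differential Geom. 67 (2004).

\bibitem[Os]{Os} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[Pi]{Pi} G. Pisier, \emph{Martingales with values in uniformly convex spaces}, Israel J. Math. 20 (1975).

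\bibitem[So]{So} T. Soma, \emph{Bounded cohomology and topologically tame Kleinian groups}, Duke Math. J. 88 (1997).

\end{thebibliography}

\end{document}
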